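# Self-avoiding walk on arbitrary lattices in ten or more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that self-avoiding walk on $\mathbb Z^d$, $d\ge10$, has mean-field behaviour for every finite symmetric generating set of steps and every choice of positive symmetric step weights. The critical bubble diagram is finite, the weighted number of $n$-step walks is $A\mu_c^n(1+O(n^{-1/10}))$, and the rescaled walk converges to a nondegenerate Brownian motion. The proof needs no small parameter, no lace expansion and no numerical estimate. The first two conclusions hold on every Cayley graph whose generators include ten independent central elements, such as the product of an arbitrary Cayley graph with $\mathbb Z^{10}$.

## 1 Introduction

A path in a graph is a **self-avoiding walk** (SAW) if no vertex occurs on it twice. The universality hypothesis predicts that long SAWs are insensitive to the local structure of the lattice, and that above four dimensions they behave like ordinary random walks. Two questions test this prediction.

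**Question 1.1.** Is the number of $n$-step SAWs asymptotic to a pure exponential on *every* high-dimensional lattice?

**Question 1.2.** Does SAW converge to Brownian motion on *every* such lattice?

Here a lattice means a Cayley graph of $\mathbb Z^d$, possibly with edge weights. Hara and Slade [8] proved both statements for the nearest-neighbour lattice with $d\ge5$. Their method and its successors are perturbative: they require a bubble diagram to be small, and not merely finite. High dimension does not by itself make the interaction small. For instance, give weight $1$ to two coordinate directions of $\mathbb Z^{100}$ and a tiny weight to the others. Then even the random walk bubble diagram is as large as one likes. To our knowledge, neither question had been answered in any dimension.

In this paper we answer both affirmatively for all $d\ge10$.

Let $\Gamma$ be a group with a finite symmetric generating set $\mathcal S\not\ni1$, and let $D:\mathcal S\to(0,\infty)$ satisfy $D(s^{-1})=D(s)$. We say that $\mathcal S$ has **ten central directions** if it contains central elements $e_1,\dots,e_{10}$ that generate a free abelian group of rank ten. Every generating set of $\mathbb Z^d$, $d\ge10$, has this property.

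A **path** of length $n$ is a word $\omega=s_1\cdots s_n$ with letters in $\mathcal S$. We write $\omega_t\in\Gamma$ for the product of its first $t$ letters, $\omega^+=\omega_n$ for its endpoint, and $R(\omega)=\{\omega_0,\dots,\omega_n\}$ for its range. Let $\Omega_n$ be the set of self-avoiding paths of length $n$, and let $\Omega=\bigcup_n\Omega_n$. Every path has the weight $w_z(\omega)=\prod_i zD(s_i)$, and the weight of a set is the sum of the weights of its elements. Put $Z(n)=w_1(\Omega_n)$, and let $\mathbb P_n$ be the probability measure on $\Omega_n$ proportional to the weight.

By submultiplicativity, the connective constant $\mu_c=\lim Z(n)^{1/n}$ exists and $Z(n)\ge\mu_c^n$. We set $z_c=1/\mu_c$ and define the susceptibility and the two-point function by
$$\chi(z)=w_z(\Omega),\qquad G(z;x)=w_z(\{\omega\in\Omega:\omega^+=x\}).$$

**Theorem 1.3 (Counting walks).** *Suppose that $\mathcal S$ has ten central directions. Then, for every choice of $D$, there is a constant $A\in[1,\infty)$ such that*
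$$\sum_{x\in\Gamma}G(z_c;x)^2<\infty\qquad\text{and}\qquad Z(n)=A\mu_c^n\bigl(1+O(n^{-1/10})\bigr).$$
*In particular, $\chi(z)\sim Az_c/(z_c-z)$ as $z\uparrow z_c$.*

**Theorem 1.4 (Scaling limit).** *Let $\Gamma=\mathbb Z^d$ with $d\ge10$, and let $\mathcal S$ and $D$ be arbitrary. Under $\mathbb P_n$, the covariance matrix of $n^{-1/2}\omega_n$ converges to a positive definite matrix $\Sigma$. The linearly interpolated process $(n^{-1/2}\omega_{nt})_{0\le t\le1}$ converges in distribution, in the uniform topology, to Brownian motion with covariance $\Sigma$.*

We next describe the closest earlier work. Brydges and Spencer [1] introduced the lace expansion to treat weak self-avoidance in dimensions $d\ge5$. It was extended to the strictly self-avoiding nearest-neighbour walk in sufficiently high dimension by Slade [17], and then to all $d\ge5$, with computer assistance, in [8]. It also handles sufficiently spread-out walks [14] and the body-centred cubic lattice with $d\ge6$ [7]. Duminil-Copin and Panis [5], and Duminil-Copin, Markar, Panis and Slade [4], obtain mean-field bounds without the lace expansion. They still require weak repulsion or a sufficiently spread-out step distribution.

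On nonamenable graphs there is a perturbative criterion of Nachmias and Peres [16]. There are also non-perturbative results, including those of Hutchcroft [9] for graphs with a nonunimodular transitive group of automorphisms, and of Lehner, Lindorfer and Panagiotis [12] for graphs with more than one end.

Hutchcroft [9] suggested that $Z(n)\asymp\mu_c^n$ on every transitive graph whose volume growth is at least quintic. Theorem 1.3 confirms this, in a sharper form, for all Cayley graphs of abelian groups of rank at least ten. We do not prove the full prediction: dimensions five to nine, and graphs without enough central directions, are outside the scope of our argument.

### 1.1 Projections, cubes and slots

From now on we fix ten central directions $e_1,\dots,e_{10}$. For $I\subseteq\{1,\dots,10\}$, let $N_I=\langle e_i:i\in I\rangle$ and let $\pi_I:\Gamma\to\Gamma/N_I$ be the quotient map. We call the letters $e_i^{\pm1}$, $i\in I$, the **$I$-letters**. The **$I$-skeleton** of a path is obtained by replacing each of its $I$-letters with a blank. It determines the projected path $(\pi_I\omega_t)_t$.

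Let $T$ be a set of positions at which $\omega$ has $I$-letters. The **$I$-cube** $Q=Q(\omega,T)$ consists of all paths obtained by substituting arbitrary $I$-letters at these positions. We call these positions **free**, and call $|T|$ the **dimension** of $Q$. Under the probability measure $\mathbb P_Q$ on $Q$ proportional to the weight, the free letters are i.i.d. Their products form a random walk on $N_I\cong\mathbb Z^{|I|}$, so the product $\Xi_m$ of $m$ of them satisfies the standard bound
$$\sup_x\mathbb P(\Xi_m=x)\le C(m+1)^{-|I|/2}.\tag{1.1}$$

A position $t$ is an **$I$-slot** of $\omega$ if the $t$-th letter is an $I$-letter and
$$\pi_I\omega_s\ne\pi_I\omega_u\quad\text{whenever } s<t\le u\text{ and }(s,u)\ne(t-1,t).$$
Thus slots are cut times of the projected path, and they depend only on the skeleton. Their basic property is that
$$Q(\omega,T)\subseteq\Omega\quad\text{whenever $\omega\in\Omega$ and $T$ is a set of $I$-slots of $\omega$.}\tag{1.2}$$
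Indeed, let $s<u$. If $T$ misses $(s,u]$, then $\omega_s^{-1}\omega_u$ is constant on the cube. Otherwise the two points either have different projections or are consecutive.

Call $E\subseteq\Gamma$ **thin** if it has at most one point in each coset of $N_{\{1,\dots,5\}}$. Singletons are thin, and so is every subgroup of $N_{\{6,\dots,10\}}$. Our main technical result is the following.

**Theorem 1.5.** *Suppose that $\mathcal S$ has ten central directions. There is a constant $C$ such that, for every $n\ge0$ and every thin set $E$,*
$$Z(n)\le C\mu_c^n\qquad\text{and}\qquad\mathbb P_n(\omega^+\in E)\le C(n+1)^{-11/5}.$$

### 1.2 About the proofs and organization

Section 2 proves Theorem 1.5. We translate one walk relative to another until their projections almost touch, cut both at that place, and reconnect the four halves into two new walks. This operation can be performed in many ways, but it can be undone only at slots. Iterating it shows that any sufficiently heavy set of walks is dense in cubes of high dimension. An entropy argument turns this into delocalization of the endpoint.

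All these estimates are made relative to a normalization $Y(z)$, about which we initially know only that it is finite below $z_c$. A last use of the same operation shows that $Y$ is bounded.

Section 3 deduces Theorems 1.3 and 1.4 by decoupling the two ends of a walk. Section 4 contains remarks and questions.

Several ingredients have precedents. Translating two objects until they touch is the basis of polygon joining, as used by Madras [13] and Hammond [6]. Comparing the numbers of ways to perform and to undo a modification goes back to Kesten [11]. Duminil-Copin, Glazman, Hammond and Manolescu [3] resample local patterns to delocalize the endpoint. Section 3.1 is close in spirit to the coupling of Markering [15], and the moment recursion in Section 3.3 is a classical device for mixing sequences [10].

Constants $c,C>0$ may depend on $(\Gamma,\mathcal S,D)$, on the $e_i$, and on parameters that have been explicitly fixed. They never depend on $z$ or on the lengths of paths. The weight of a tuple of paths is the product of their weights.

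## 2 Proof of Theorem 1.5

In this section $z\in[z_c/2,z_c)$ and $w=w_z$. For $V\subseteq\{1,\dots,10\}$, define
$$\ell_V(\omega)=|\pi_VR(\omega)|,\qquad W_V(\omega,\omega')=\bigl|\pi_V\bigl(R(\omega)R(\omega')^{-1}\bigr)\bigr|.$$
These cardinalities do not change when either range is replaced by a left translate. In particular, they can only decrease on passing to subwords. They are also invariant under the reversal $s_1\cdots s_n\mapsto s_n^{-1}\cdots s_1^{-1}$, and $W_V$ is symmetric.

Put $U=\{1,\dots,5\}$, $U'=\{6,\dots,10\}$ and $\ell=\ell_U$, and define
$$\chi_S(z)=w(\{\omega\in\Omega:\ell(\omega)\le S\}),\qquad Y=Y(z)=\sup_{S\ge1}S^{-1.1}\chi_S(z).$$
Then $1\le Y\le\chi(z)<\infty$. A path of length $n$ has $\ell\le n+1$, so
$$\sum_{k\le n}w(\Omega_k)\le(n+1)^2\,Y.\tag{2.1}$$

### 2.1 Switching two walks

Fix a nonempty set $I$ and an index $j\notin I$. Write $V=I\cup\{j\}$, $e=e_{\min I}$ and $f=e_j$.

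Let $\omega,\omega'\in\Omega$ and $y\in\pi_V(R(\omega)R(\omega')^{-1})$. The elements $\pi_I(\omega_s\omega_t'^{-1})$ lying above $y$ form a finite nonempty subset of a coset of the infinite cyclic group $\langle\pi_If\rangle$. Order this coset by powers of $f$. Let $(s,t)$ be the lexicographically first pair giving the highest of these elements.

Cut $\omega$ at time $s$. Let $\alpha_1$ be the first part and $\alpha_2$ the reversal of the second. Cut $\omega'$ at time $t$. Let $\beta_1$ be the reversal of the first part and $\beta_2$ the second. A **switch at $y$** replaces $(\omega,\omega')$ by one of the pairs
$$(\alpha_1\,fef\,\beta_1,\ \alpha_2\,fef\,\beta_2)\quad\text{(type 1)},\qquad(\alpha_1\,fef\,\beta_2,\ \alpha_2\,fef\,\beta_1)\quad\text{(type 2)}.$$

**Lemma 2.1.**

1. *The new paths are self-avoiding, and each inserted letter $e$ occupies an $I$-slot.*
2. *The weight of the new pair is at least $c\,w(\omega)w(\omega')$. The triple $(\omega,\omega',y)$ is determined by the new pair, the type, and the positions of these two slots.*
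3. *For at least one type, the new pair has $W_V\ge W_V(\omega,\omega')/4$.*

*Proof.* Translate $\alpha_a\,fef\,\beta_b$ so that $\alpha_a$ ends at $\omega_s$. Then $\alpha_a$ lies in $R(\omega)$, and $\beta_b$ lies in $gR(\omega')$, where $g=\omega_s\omega_t'^{-1}ef^2$. The two intermediate points both project to $\pi_I(\omega_sf)$.

For item 1, it suffices to check that $\pi_IR(\omega)$, $\{\pi_I(\omega_sf)\}$ and $\pi_I(gR(\omega'))$ are pairwise disjoint. Modulo $N_I$, the three possible coincidences $\omega_u=g\omega'_v$, $\omega_u=\omega_sf$ and $\omega_sf=g\omega'_v$ would give, respectively,
$$\omega_u\omega_v'^{-1}=\omega_s\omega_t'^{-1}f^2,\qquad\omega_u\omega_t'^{-1}=\omega_s\omega_t'^{-1}f,\qquad\omega_s\omega_v'^{-1}=\omega_s\omega_t'^{-1}f.$$
Each contradicts the choice of $(s,t)$.

For item 2, the weight is multiplied by $w(fef)^2\ge c$. The stated data determine the four halves. Hence they determine $\omega,\omega',s,t$, and also $y=\pi_V(\omega_s\omega_t'^{-1})$.

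For item 3, note that $W_V(\omega,\omega')\le\sum_{a,b}W_V(\alpha_a,\beta_b)$. Take the largest term, and choose the type that puts the corresponding $\alpha_a$ and $\beta_b$ in different paths. ∎

### 2.2 Heavy families are flexible

A **heavy family** is a sequence $(z_n,\mathcal A_n)$, indexed by an infinite set of positive integers, such that $z_n\in[z_c/2,z_c)$, $\mathcal A_n\subseteq\Omega_n$, and
$$w_{z_n}(\mathcal A_n)\ge n^{-p}\,Y(z_n)\tag{2.2}$$
for some $p>0$ and all large $n$. We suppress $z_n$ from the notation. A *sample* from $\mathcal A_n$ is an element chosen with probability proportional to its weight.

For $\kappa>0$, the family is **$(I,\kappa)$-flexible** if there are $\rho>0$ and $L<\infty$ with the following property. For every large $n$ there is a collection of disjoint $I$-cubes $Q$, each of dimension at least $n^\kappa$ and satisfying $\mathbb P_Q(\mathcal A_n)\ge n^{-L}$, which together carry at least a proportion $\rho$ of the weight of $\mathcal A_n$.

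Let $\kappa_I\in[0,1]$ be the supremum of these $\kappa$, with $\kappa_I=0$ if there are none.

**Proposition 2.2.** *Let $I\neq\emptyset$, $j\notin I$ and $\theta>0$. Suppose that, for large $n$, two independent samples from a heavy family satisfy $W_{I\cup\{j\}}\ge n^\theta$ with probability bounded away from zero. Then $\kappa_I\ge\theta/2$.*

*Proof.* Write $V=I\cup\{j\}$. Let $\omega,\omega'$ be the samples, and let $\mathcal E$ be the event in the statement, so that $\mathbb P(\mathcal E)\ge\rho$ for some $\rho>0$. Fix $0<\kappa<\theta/2$ and an integer $k$ with $k(\theta-2\kappa)>2p+4$, where $p$ is as in (2.2).

On $\mathcal E$, perform successive switches. At each step choose $y$ uniformly among its $W_V$ possible values, and choose the type giving the larger new value of $W_V$, using type 1 in a tie. All the cutting positions and types are functions of the two original $I$-skeletons and of independent auxiliary randomness. Let $\tau\ge1$ be the first step after which the two paths together have at least $3n^\kappa$ $I$-slots.

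*Step 1: the process stops quickly.* During the first $k$ steps we have $W_V\ge4^{-k}n^\theta$. By Lemma 2.1, a pair with fewer than $3n^\kappa$ slots arises from at most $18n^{2\kappa}$ triples, each consisting of a preceding pair and a value of $y$. Induction on $t\le k$ therefore gives
$$\mathbb P\bigl(\mathcal E,\ \tau>t,\ \text{the pair after $t$ steps is }(\gamma,\gamma')\bigr)\le(Cn^{2\kappa-\theta})^t\,\frac{w(\gamma)w(\gamma')}{w(\mathcal A_n)^2}.$$
After $k$ steps both paths are self-avoiding and have length at most $2n+6k$. Summing and using (2.1) and (2.2), we obtain
$$\mathbb P(\mathcal E,\tau>k)\le Cn^{k(2\kappa-\theta)+2p+4}\longrightarrow0.$$

On $\mathcal E\cap\{\tau\le k\}$, at most $2k$ of the slots at time $\tau$ are occupied by inserted letters. The other slots are occupied by letters of $\omega$ or $\omega'$, possibly inverted. For large $n$, at least $n^\kappa$ of them come from a single original path. Hence one of the two original paths supplies at least $n^\kappa$ slots with probability at least $\rho/3$.

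We treat the case in which this path is $\omega$; the other case is identical. Let $T$ be the set of positions in $\omega$ of the letters occupying slots at time $\tau$. Put $T=\emptyset$ outside $\mathcal E\cap\{\tau\le k\}$.

*Step 2: the family is dense in $Q(\omega,T)$.* Call the list of cutting positions and types up to time $\tau\le k$ the *history*. There are at most $Cn^{2k}$ histories.

A fixed history $h$ defines a map $\Phi_h$ on all pairs of words of length $n$, self-avoiding or not. This map rearranges the letters, inverts some of them, and inserts some fixed letters. It is injective and multiplies weights by at least $c$. By (2.1), the set $\mathcal D_h=\Phi_h^{-1}(\Omega\times\Omega)$ has weight at most $Cn^4Y^2$.

For $(\gamma,\gamma')\in\mathcal D_h$, let $T_h$ be the set of positions of $\gamma$ that become slots of $\Phi_h(\gamma,\gamma')$. It depends only on the skeletons. By (1.2), the sets $Q(\gamma,T_h)\times\{\gamma'\}$ are contained in $\mathcal D_h$, and hence they partition it.

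It follows that the pairs in $\mathcal D_h\cap\mathcal A_n^2$ with $\mathbb P_{Q(\gamma,T_h)}(\mathcal A_n)<n^{-L}$ have total weight at most $n^{-L}w(\mathcal D_h)$. Take $L=2k+2p+5$, sum over $h$, and divide by $w(\mathcal A_n)^2$. The result is $O(1/n)$. Thus, for large $n$,
$$\mathbb P\bigl(|T|\ge n^\kappa\text{ and }\mathbb P_{Q(\omega,T)}(\mathcal A_n)\ge n^{-L}\bigr)\ge\rho/4.\tag{2.3}$$

*Step 3: making the cubes disjoint.* Given the skeleton of $\omega$, the set $T$ is independent of $\omega$. We may therefore replace $T$, for each skeleton, by a deterministic set that maximizes the conditional probability of the event in (2.3). The bound (2.3) remains true. Once $T$ is a function of the skeleton, any two cubes $Q(\omega,T)$ are equal or disjoint. Hence the family is $(I,\kappa)$-flexible. ∎

### 2.3 Comparing projections

Proposition 2.2 produces cubes from large projections. The next lemma produces large projections from cubes.

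**Lemma 2.3.** *Let $H$ and $V$ be disjoint with $|H|=2$, and let $\varepsilon>0$. For all sufficiently large $n$, every $H$-cube $Q$ of paths of length $n$, and every finite nonempty $F\subseteq\Gamma$,*
$$\mathbb P_Q\Bigl(\bigl|\pi_V(FR(\omega)^{-1})\bigr|<n^{-2\varepsilon}K\,|\pi_{V\cup H}F|\Bigr)\le2^{-\lfloor n^\varepsilon\rfloor},$$
*where $K$ is the dimension of $Q$.*

*Proof.* Passing to a subset of $F$ with the same image, we may assume that $\pi_{V\cup H}$ is injective on $F$. The event is empty if $K\le n^{2\varepsilon}$, so suppose otherwise. Choose $\lfloor n^\varepsilon\rfloor$ disjoint blocks, each consisting of $m=\lfloor n^{-\varepsilon}K\rfloor$ successive free positions.

Consider one block $t_1<\dots<t_m$ and put $x_a=\omega_{t_a}$. Let $M$ count the quadruples $(u,u',a,b)\in F^2\times\{1,\dots,m\}^2$ with $\pi_V(ux_a^{-1})=\pi_V(u'x_b^{-1})$, or equivalently with
$$\pi_Vu'=\pi_V(ux_a^{-1}x_b).$$
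By centrality, $x_a^{-1}x_b$ is a deterministic element multiplied by the product of $|a-b|$ free letters of the block, or by the inverse of that product.

Given $u,a,b$, projecting by $\pi_{V\cup H}$ therefore leaves at most one deterministic candidate for $u'$. Since $\pi_V$ is injective on $N_H$, the equation then prescribes the product of the free letters. By (1.1),
$$\mathbb EM\le C|F|\sum_{a,b}(1+|a-b|)^{-1}\le C|F|\,m\log n.$$
With probability at least $1/2$ we have $M\le2C|F|m\log n$. In that case Cauchy–Schwarz gives
$$|\pi_V(FR(\omega)^{-1})|\ge(|F|m)^2/M\ge n^{-2\varepsilon}K|F|.$$
The variables $M$ for different blocks are independent, which proves the lemma. ∎

Call a heavy family **regular** if for every $V$ there is a number $\lambda_V$ such that $\ell_V(\omega)=n^{\lambda_V+o(1)}$ uniformly on $\mathcal A_n$. Every heavy family has a regular heavy subfamily retaining a proportion $n^{-o(1)}$ of its weight. To find one, sort the walks according to the numbers $\lfloor\log_2\ell_V\rfloor$, keep the heaviest class, and pass to a subsequence.

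**Proposition 2.4.** *Every regular heavy family satisfies*
$$\kappa_U\ge\lambda_U=\lambda_{U'}\ge1/2.$$

*Proof.* Let $|H|=2$. We first show that
$$\lambda_V\ge\kappa_H\qquad\text{if }V\cap H=\emptyset,\tag{2.4}$$
$$2\kappa_I\ge\kappa_H+\lambda_{I\cup\{j\}\cup H}\qquad\text{if $I\ne\emptyset$ and $I,\{j\},H$ are pairwise disjoint.}\tag{2.5}$$

Suppose that the family is $(H,\kappa)$-flexible. A sample lies in one of the corresponding cubes with probability at least $\rho$. Given that it lies in a particular cube, the exceptional event of Lemma 2.3 has probability at most $n^L2^{-\lfloor n^\varepsilon\rfloor}=o(1)$, for any fixed $F$.

Taking $F=\{1\}$ gives $\lambda_V\ge\kappa-2\varepsilon$. Taking $V=I\cup\{j\}$, and letting $F$ be the range of an independent sample, gives
$$W_V\ge n^{\kappa+\lambda_{V\cup H}-3\varepsilon}$$
with probability at least $\rho/2$. Apply Proposition 2.2, and let $\varepsilon\downarrow0$ and $\kappa\uparrow\kappa_H$. This proves both inequalities when $\kappa_H>0$. When $\kappa_H=0$, (2.4) is trivial, and (2.5) follows from Proposition 2.2 because $W_V(\omega,\omega')\ge\ell_{V\cup H}(\omega)$.

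Now take $H=\{6,7\}$, $H'=\{9,10\}$ and $j=8$. Two applications of (2.5) give
$$2\kappa_H\ge\kappa_{H'}+\lambda_{U'},\qquad2\kappa_{H'}\ge\kappa_H+\lambda_{U'}.$$
Hence $\kappa_H,\kappa_{H'}\ge\lambda_{U'}$. By (2.4), $\lambda_U\ge\lambda_{U'}$, and exchanging the roles of $U$ and $U'$ gives equality.

Next, (2.5) with $I=U$, followed by (2.4), yields
$$2\kappa_U\ge\kappa_H+\lambda_{\{1,\dots,8\}}\ge\kappa_H+\kappa_{H'}\ge2\lambda_U.$$
Finally, the map $(\pi_U,\pi_{U'})$ is injective. Thus $\ell_U\ell_{U'}\ge n+1$ on $\Omega_n$, and so $\lambda_U\ge1/2$. ∎

### 2.4 Delocalization of the endpoint

The cubes found above may contain many paths that are not self-avoiding. The next lemma shows that this does not prevent delocalization, provided there are few displacements that cause an intersection.

**Lemma 2.5.** *There are constants $c_0,C>0$ with the following property. Let $Q$ be a $U$-cube of dimension $K$, let $h\ge1$, and let $\mathcal C\subseteq Q\cap\Omega$ satisfy $\mathbb P_Q(\mathcal C)\ge e^{-h}$. Suppose that all walks in $\mathcal C$ have the same endpoint and satisfy*
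$$|R(\omega)R(\omega)^{-1}\cap N_U|\le c_0(K/h)^{5/2}.\tag{2.6}$$
*Then $\mathbb P_Q(\mathcal C)\le C(h/K)^{5/2}\,\mathbb P_Q(\Omega)$.*

*Proof.* Let $M=\lceil1000h\rceil$. The left side of (2.6) is at least one, so $K\ge M$ if $c_0$ is small. Divide the free positions into $M$ consecutive blocks, each of size at least $\lfloor K/M\rfloor$. By (1.1), the product of the free letters in a block takes any given value with $\mathbb P_Q$-probability at most $q:=C(h/K)^{5/2}$.

The measure $\nu=\mathbb P_Q(\,\cdot\mid\mathcal C)$ has relative entropy at most $h$ with respect to the product measure $\mathbb P_Q$. Let $h_i$ be the conditional relative entropy of block $i$ given the earlier blocks, and let $h_i'$ be that given the later blocks. The chain rule gives $\sum_ih_i\le h$ and $\sum_ih_i'\le h$. Fix $i$ with $h_i+h_i'\le1/500$, and let $a$ and $b$ be the first and last positions of this block.

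Sample $\omega$ from $\nu$. Obtain $\tilde\omega$ by replacing the free letters of block $i$ with fresh i.i.d. letters, distributed as under $\mathbb P_Q$. If $\tilde\omega$ is not self-avoiding, then one of three events occurs.

* *Its part up to time $b$ is not self-avoiding.* This part depends only on blocks $1,\dots,i$. By Pinsker's inequality, their joint law is within $\sqrt{h_i/2}<1/20$ in total variation of their law under $\nu$. So this event has probability at most $1/20$.
* *Its part from time $a-1$ onwards is not self-avoiding.* The same argument with $h_i'$ bounds the probability by $1/20$.
* *$\tilde\omega_s=\tilde\omega_u$ for some $s<a-1$ and $u>b$.* Here $\tilde\omega_s=\omega_s$ and $\tilde\omega_u=\xi\omega_u$, where $\xi\in N_U$ is the product of the new letters times the inverse of the product of the old ones. Hence $\xi\in R(\omega)R(\omega)^{-1}\cap N_U$. Given $\omega$, this has probability at most $c_0(K/h)^{5/2}q$, which is at most $1/10$ if $c_0$ is small.

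Thus $\tilde\omega\in\Omega$ with probability at least $3/4$.

Let $\mathcal G$ be the event, depending only on the letters outside block $i$, that a fresh block produces a self-avoiding walk with conditional probability at least $1/2$. Markov's inequality gives $\nu(\mathcal G)\ge1/2$, and by definition $\mathbb P_Q(\Omega)\ge\mathbb P_Q(\mathcal G)/2$. Given the letters outside the block, prescribing the endpoint prescribes the product of the free letters inside it. Therefore
$$\mathbb P_Q(\mathcal C)\le2\,\mathbb P_Q(\mathcal C\cap\mathcal G)\le2q\,\mathbb P_Q(\mathcal G)\le4q\,\mathbb P_Q(\Omega).\qquad∎$$

**Proposition 2.6.** *For every $\varepsilon,p>0$ there is a constant $C$ such that, for all $z\in[z_c/2,z_c)$, all $n,S\ge1$ and all thin $E$,*
$$w(\{\omega\in\Omega_n:\ell\le n^{1/3}\})\le Cn^{-p}Y\tag{2.7}$$
*and*
$$w(\{\omega\in\Omega_n:S/2<\ell\le S,\ \omega^+\in E\})\le S^{-5/2+\varepsilon}\,w(\{\omega\in\Omega_n:\ell\le S\})+Cn^{-p}Y.\tag{2.8}$$

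*Proof.* By (2.1), both bounds hold on any bounded range of $n$ once $C$ is large. If (2.7) failed, we would obtain a heavy family with $\ell\le n^{1/3}$. A regular subfamily would then contradict Proposition 2.4.

Suppose that (2.8) fails. Then it fails with $C=1$ along a sequence $n\to\infty$, for some $z_n,S_n,E_n$. The sets on its left side form a heavy family. Take a regular subfamily $(\mathcal A_n)$ retaining a proportion $n^{-o(1)}$ of the weight. With $\lambda=\lambda_U\ge1/2$, we have $S_n=n^{\lambda+o(1)}$ and
$$w(\mathcal A_n)\ge n^{-(5/2-\varepsilon)\lambda-o(1)}\,w(\{\omega\in\Omega_n:\ell\le S_n\}).\tag{2.9}$$

Let $4\lambda/5<\kappa<\lambda$. By Proposition 2.4 the family is $(U,\kappa)$-flexible. Let $Q$ be one of the resulting cubes. The endpoints of its paths lie in a single coset of $N_U$, so all walks in $\mathcal A_n\cap Q$ have the same endpoint. Since $\pi_{U'}$ is injective on $N_U$, these walks also satisfy
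$$|R(\omega)R(\omega)^{-1}\cap N_U|\le\ell_{U'}(\omega)^2=n^{2\lambda+o(1)}.$$
As $2\lambda<5\kappa/2$, Lemma 2.5 applies for large $n$ with $h=O(\log n)$. It gives
$$w(\mathcal A_n\cap Q)\le n^{-5\kappa/2+o(1)}\,w(\Omega\cap Q).$$

The function $\ell$ is constant on every $U$-cube, so $\ell\le S_n$ throughout $Q$. Summing over the disjoint cubes, we get
$$w(\mathcal A_n)\le n^{-5\kappa/2+o(1)}\,w(\{\omega\in\Omega_n:\ell\le S_n\}).$$
This contradicts (2.9) when $\kappa$ is close enough to $\lambda$. ∎

### 2.5 Removing the normalization

Let $J(\omega)$ be the number of $\{6,7\}$-slots of $\omega$.

**Proposition 2.7.** *There is a constant $C$ such that, for all $z\in[z_c/2,z_c)$,*
$$Y(z)\le C\qquad\text{and}\qquad\chi(z)^2\le C\sum_{\omega\in\Omega}w_z(\omega)J(\omega).$$

*Proof.* By (1.2), the cubes obtained by freeing all the $\{6,7\}$-slots partition $\Omega_n$. Apply Lemma 2.3 to them with $V=U$, $F=\{1\}$ and $\varepsilon=1/600$. For large $n$, the walks with $\ell<n^{-1/300}J$ then carry at most a proportion $2^{-\lfloor n^{1/600}\rfloor}$ of $w(\Omega_n)$.

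A walk with $J>\ell^{1.01}$ either is one of these or has $\ell\le n^{1/3}$. Using (2.1), (2.7) and $J\le n$, we obtain
$$\sum_{\omega\in\Omega:\ J>\ell^{1.01}}w(\omega)J(\omega)\le CY.\tag{2.10}$$

Let $E=N_{\{6,7,8\}}$, which is thin. A walk of length $n\ge1$ with $\ell>S/2$ has $n\ge S/4$. Hence (2.10), and (2.8) with $\varepsilon=0.01$ and $p=4$, give
$$\sum_{\omega\in\Omega:\ \omega^+\in E}w(\omega)J(\omega)\le CY+\sum_{S=1,2,4,\dots}S^{1.01}\bigl(S^{-2.49}\chi_S(z)+CS^{-3}Y\bigr)\le CY.\tag{2.11}$$
The last step uses $\chi_S\le S^{1.1}Y$.

Now take any two SAWs with $\ell\le S$. Perform a switch of type 1 with $I=\{6,7\}$, $j=8$ and $y$ equal to the identity. This value of $y$ is available because both ranges contain $1$. The first new walk ends at $\omega_s\omega_t'^{-1}ef^2\in E$. The second has $\ell\le2S+2\le4S$. By Lemma 2.1 and (2.11),
$$\chi_S(z)^2\le CY\sum_{\omega\in\Omega:\ \ell\le4S}w(\omega)J(\omega).\tag{2.12}$$
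By (2.10), the sum on the right is at most $CY+(4S)^{1.01}\chi_{4S}(z)\le CS^{2.11}Y$. Consequently
$$S^{-1.1}\chi_S(z)\le CS^{-0.045}\,Y.$$

There is therefore an $S_0$, independent of $z$, such that the left side is at most $Y/2$ for all $S\ge S_0$. Since $Y$ is finite, it follows that $Y\le\chi_{S_0}(z)$.

By (2.7), there is an $n_0\ge S_0^3$, independent of $z$, such that walks of length greater than $n_0$ contribute at most $Y/2$ to $\chi_{S_0}(z)$. Hence
$$Y\le2\sum_{n\le n_0}z_c^nZ(n).$$
This is the first assertion. Letting $S\to\infty$ in (2.12) gives the second. ∎

*Proof of Theorem 1.5.* Since $J$ is at most the length, Proposition 2.7 gives $\chi^2\le C\chi'$. Integrating $-(1/\chi)'\ge c$ from $z$ to $z_c$ yields $\chi(z)\le C/(z_c-z)$.

Put $a_n=z_c^nZ(n)$. We pass to these coefficients by the argument of [9, Lemma 3.4]. Submultiplicativity gives $\sqrt{a_n}\le(a_k+a_{n-k})/2$ for $0\le k\le n$. Summing over $k$, we get for $n\ge1$
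$$(n+1)\sqrt{a_n}\le\sum_{k\le n}a_k\le3\,\chi\Bigl(\frac{nz_c}{n+1}\Bigr)\le C(n+1).$$
Thus $a_n\le C$.

Since $Y$ is bounded, we may let $z\uparrow z_c$ in (2.8) and in the bound $\chi_S\le CS^{1.1}$. Let $g_m$ be the $w_{z_c}$-weight of the walks in $\Omega_m$ with $\ell\le n^{0.9}$. This sequence is submultiplicative in $m$, is bounded by $C$, and has sum at most $Cn^{0.99}$. Hence $g_m\le1/2$ for some $1\le m\le Cn^{0.99}$, and so $g_n\le C\exp(-cn^{0.01})$.

For the remaining walks, sum (2.8), with $\varepsilon=0.01$ and $p=4$, over dyadic $S\in[n^{0.9},4n]$. Those ending in $E$ have weight at most $Cn^{-0.9\cdot2.49}\le Cn^{-11/5}$. Since $a_n\ge1$, the theorem follows. ∎

## 3 Sharp asymptotics and the scaling limit

In this section $w=w_{z_c}$. We write $a_n=w(\Omega_n)\in[1,C]$ and $a_n(x)=w(\{\omega\in\Omega_n:\omega^+=x\})$. Applying Theorem 1.5 to the longer of two walks gives
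$$\sup_x\,(a_i*a_j)(x)\le C(1+i+j)^{-11/5}.\tag{3.1}$$

### 3.1 Decoupling the two ends

Let $f=e_{10}$ and $u=w(f)$. Since $u^n\le a_n(f^n)\to0$, we have $u<1$. Define
$$\eta_r=\sum_{i,j\ge0}(a_i*a_j)(f^{-r})>0.$$
By (3.1) and dominated convergence, $\eta_r\to0$ as $r\to\infty$.

Suppose that $\alpha f^r$ and $f^r\beta$ are self-avoiding but $\alpha f^r\beta$ is not. Then a suffix of $\alpha$ and a prefix of $\beta$ have product $f^{-r}$. Hence, uniformly in $a$ and $b$,
$$w\bigl(\{(\alpha,\beta)\in\Omega_a\times\Omega_b:\ \alpha f^r,\,f^r\beta\in\Omega,\ \alpha f^r\beta\notin\Omega\}\bigr)\le C\eta_r.\tag{3.2}$$

Two paths have a **common run** at time $t$ if both have the letter $f$ in all the positions $t+1,\dots,t+r$. Let $b_n$ be the weight of the pairs in $\Omega_n^2$ with no common run.

**Lemma 3.1.** *There are $c,C>0$ such that $b_n\le C\exp(-cnu^{2r})$ for all $n$ and all sufficiently large $r$.*

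*Proof.* For $t\ge2k$, call $\alpha\in\Omega_t$ *good* if both of the following hold:

* no suffix with more than $k$ letters has product in $\langle f\rangle$;
* the letters in positions $t-2k+1,\dots,t-k$ are not all equal to $f$.

The subgroup $\langle f\rangle$ is thin, so the walks that are not good have weight at most $C(k^{-1/5}+u^k)$. Fix $k$, independently of $r$, so that this is at most $1/(8\sup_na_n)$.

For good $\alpha$, let $\alpha_{t-i}$ be the highest point of $R(\alpha)$ on the line $\alpha^+\langle f\rangle$. Then $i\le k$. Replace the last $i$ letters by $f$ to obtain $\tilde\alpha$. The path $\tilde\alpha f^r$ is self-avoiding for every $r$. Only the last $k$ letters can change, so the image of any set of good walks has at least $c$ times its weight.

Apply the same construction with $f^{-1}$ and reverse the paths. This shows that, for each $t'\ge2k$, the walks $\beta\in\Omega_{t'}$ with $f^r\beta\in\Omega$ have weight at least $c$.

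Suppose that $b_t\ge1/2$ for all $t\le N$, and let $2k\le t\le N$. The pairs $(\alpha,\alpha')$ of good walks of length $t$ with no common run have weight at least $1/4$. Form all the pairs
$$(\tilde\alpha f^r\beta,\ \tilde\alpha'f^r\beta'),\qquad\beta,\beta'\in\Omega_{2N-t},\quad f^r\beta,\,f^r\beta'\in\Omega.$$
By (3.2), those lying in $\Omega_{2N+r}^2$ have weight at least $(c-C\eta_r)u^{2r}$. For large $r$ this is at least $c'u^{2r}$.

Each such pair has its first common run at a time in $(t-2k,t]$. Indeed, there is one at time $t$. A common run at a time at most $t-2k$ would either be a common run of $(\alpha,\alpha')$ or cover the positions $t-2k+1,\dots,t-k$.

The families obtained from distinct multiples $t$ of $2k$ are therefore disjoint. It follows that $c'\lfloor N/2k\rfloor u^{2r}\le a_{2N+r}^2\le C$. Hence $b_t<1/2$ for some $1\le t\le Cu^{-2r}$. The sequence $(b_n)$ is submultiplicative and bounded by $C$, so the lemma follows. ∎

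For $\alpha,\beta\in\Omega$ define
$$K_m(\alpha,\beta)=\sum_{\gamma\in\Omega_m}w(\gamma)\,\mathbf 1[\alpha\gamma\beta\in\Omega]\le C,$$
and consider the minors
$$M_m(\alpha,\alpha';\beta,\beta')=K_m(\alpha,\beta)K_m(\alpha',\beta')-K_m(\alpha,\beta')K_m(\alpha',\beta).$$
Let $\Delta(m)$ be the supremum, over all lengths $a,a',b,b'\ge0$, of the norm of $M_m$ in $L^2(\Omega_a\times\Omega_{a'}\times\Omega_b\times\Omega_{b'},w^{\otimes4})$. These measure spaces have uniformly bounded mass.

**Proposition 3.2.** *We have $\Delta(m)\le Cm^{-1/10}$ for all $m\ge1$.*

*Proof.* *Step 1: $\liminf_{m\to\infty}\Delta(m)=0$.* Expand both products in $M_m$ as sums over pairs $(\gamma,\gamma')$ of words of length $m$. The pairs with no common run contribute at most $2b_m$ in absolute value.

Split any other pair at its first common run, as $(\gamma_1f^r\gamma_2,\ \gamma_1'f^r\gamma_2')$. Exchanging $\gamma_2$ with $\gamma_2'$ is a weight-preserving involution on these pairs. Use it to match the terms of the two sums.

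Each of two matched terms joins the left pieces $\alpha\gamma_1,\alpha'\gamma_1'$ to the right pieces $\gamma_2\beta,\gamma_2'\beta'$ through copies of $f^r$. They differ only in the pairing. If they do not cancel, then each of the four pieces is self-avoiding together with $f^r$, while some left piece and some right piece fall under (3.2).

There are at most $m$ possible times for the run, so $\|M_m\|_1\le C(b_m+mu^{2r}\eta_r)$. As $M_m$ is bounded,
$$\Delta(m)^2\le C(b_m+mu^{2r}\eta_r).$$
Take $m=\lceil u^{-2r}\eta_r^{-1/2}\rceil$. By Lemma 3.1, the right side tends to zero as $r\to\infty$.

*Step 2: a recursion.* Put
$$\tilde K(\alpha,\beta)=\sum_{\zeta\in\Omega_m}w(\zeta)K_m(\alpha,\zeta)K_m(\zeta,\beta).$$
The difference $\tilde K-K_{3m}$ is nonnegative and bounded. It is the weight of the triples $(\gamma,\zeta,\gamma')$ for which $\alpha\gamma\zeta$ and $\zeta\gamma'\beta$ are self-avoiding but $\alpha\gamma\zeta\gamma'\beta$ is not.

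For such a triple, a suffix of $\alpha\gamma\zeta$ of length at least $m$ and a prefix of $\gamma'\beta$ have product $1$. By (3.1),
$$\|\tilde K-K_{3m}\|_2^2\le C\|\tilde K-K_{3m}\|_1\le C\sum_{i\ge m,\ j\ge0}(a_i*a_j)(1)\le Cm^{-1/5}.$$

By the Cauchy–Binet formula, the minors of $\tilde K$ are
$$\frac12\sum_{\zeta,\zeta'\in\Omega_m}w(\zeta)w(\zeta')\,M_m(\alpha,\alpha';\zeta,\zeta')\,M_m(\zeta,\zeta';\beta,\beta').$$
By Cauchy–Schwarz, this function has $L^2$ norm at most $\Delta(m)^2$. Thus
$$\Delta(3m)\le\Delta(m)^2+C_1m^{-1/10}.$$

By Step 1 we can choose $m_0$ with $\Delta(m_0)\le1/2$ and $C_1m_0^{-1/10}\le1/4$. Along $m=3^km_0$, induction gives $\Delta(m)\le1/2$, and hence $\Delta(3m)\le\Delta(m)/2+C_1m^{-1/10}$. Since $1/2<3^{-1/10}$, the desired bound holds along this sequence.

*Step 3: intermediate lengths.* We have
$$K_{m+i}(\alpha,\beta)=\sum_{\zeta\in\Omega_i:\ \alpha\zeta\in\Omega}w(\zeta)K_m(\alpha\zeta,\beta).$$
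Substituting this into the minor and using Cauchy–Schwarz gives $\Delta(m+i)\le a_i\Delta(m)\le C\Delta(m)$. This completes the proof. ∎

We record two consequences. Let $F$ be a function of the first $a$ letters of a walk, and let $F'$ be a function of the last $b$ letters. Integrating $M_m$ against $F(\alpha)F'(\beta)$, with $a'=a$ and $b'=b$, gives
$$\bigl|\operatorname{Cov}_{\mathbb P_{a+m+b}}(F,F')\bigr|\le Cm^{-1/10}\|F\|_{L^2(\mathbb P_a)}\|F'\|_{L^2(\mathbb P_b)}.\tag{3.3}$$
Integrating it against $F(\alpha)$, with $a'=a$ and with $b,b'$ arbitrary, gives
$$|\mathbb E_nF-\mathbb E_{n'}F|\le Cm^{-1/10}\|F\|_{L^2(\mathbb P_a)}\qquad\text{for all }n,n'\ge a+m.\tag{3.4}$$

### 3.2 Counting walks

*Proof of Theorem 1.3.* Reversal gives $a_j(x)=a_j(x^{-1})$. Hence, by (3.1),
$$\sum_xG(z_c;x)^2=\sum_{i,j}(a_i*a_j)(1)<\infty.$$

Next, integrate $M_m$ against the constant $1$, with $a=b=k$ and $a'=b'=0$. This gives
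$$|a_{m+2k}\,a_m-a_{m+k}^2|\le Cm^{-1/10}.$$
Since $1\le a_n\le C$, the function $\phi(k)=\log(a_{m+k}/a_m)$ is bounded and satisfies $|\phi(2k)-2\phi(k)|\le Cm^{-1/10}$. Therefore
$$2\sup_k|\phi(k)|\le\sup_k|\phi(k)|+Cm^{-1/10}.$$
Thus $|\log a_{m+k}-\log a_m|\le Cm^{-1/10}$ uniformly in $k$. It follows that $a_m$ converges to some $A\in[1,\infty)$ at the stated rate. ∎

### 3.3 Convergence to Brownian motion

*Proof of Theorem 1.4.* Fix $v\in\mathbb R^d$ and put $X_t=\langle v,\omega_t\rangle$. Negating every letter preserves $\mathbb P_n$, so all increments of $X$ have mean zero.

*Moments.* Let $V_q(k)$ be the supremum of $\|X_t-X_s\|_{L^q(\mathbb P_n)}$ over all $0\le s\le t\le n$ with $t-s\le k$.

An interval whose length lies in $(k,2k]$ splits into two intervals of length at most $k$, separated by a gap of length $\lceil k^{1/4}\rceil$. By (3.3),
$$V_2(2k)\le(2+Ck^{-1/40})^{1/2}\,V_2(k)+Ck^{1/4}.$$
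Iteration along the powers of two gives $V_2(k)\le C\sqrt k$.

Because $1\le a_n\le C$, the joint law under $\mathbb P_n$ of two adjacent subwords of lengths $i$ and $j$ is at most $C\,\mathbb P_i\otimes\mathbb P_j$. Expand the fourth power of a sum of two adjacent increments, and use this bound on the mixed terms only. We obtain
$$V_4(2k)^4\le2V_4(k)^4+CV_4(k)^3V_2(k).$$
Thus $x_k=V_4(k)/\sqrt k$ satisfies $x_{2k}^4\le x_k^4/2+Cx_k^3$, and so $V_4(k)\le C\sqrt k$. The rescaled processes are therefore tight by Kolmogorov's criterion, and their squares are uniformly integrable.

*The covariance.* Let $\sigma_n^2=\mathbb E_nX_n^2$. For $n\le N$, we claim that
$$\mathbb E_NX_n^2=\sigma_n^2+O(N^{39/40}),\qquad\mathbb E_N[X_n(X_N-X_n)]=O(N^{39/40}).\tag{3.5}$$
Put $m=\lceil N^{1/4}\rceil$. If $n\le m$, both statements follow from the moment bounds. Otherwise, replace $X_n^2$ by $X_{n-m}^2$, and replace the first factor $X_n$ in the second expression by $X_{n-m}$. These replacements cost $O(N^{3/4})$. Then apply (3.4) and (3.3), respectively, together with the moment bounds.

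Combining (3.5) with reversal gives
$$\sigma_{n+n'}^2=\sigma_n^2+\sigma_{n'}^2+O\bigl((n+n')^{39/40}\bigr).$$
The theorem of de Bruijn and Erdős [2] states that $y_n/n$ has a limit in $[-\infty,\infty)$ whenever $y_{n+n'}\le y_n+y_{n'}+\psi(n+n')$, with $\psi$ positive and increasing and $\sum_n\psi(n)/n^2<\infty$. Hence $\sigma_n^2/n$ converges. The limit is a nonnegative quadratic form in $v$, which we write as $\langle v,\Sigma v\rangle$.

*The limit.* Let $B$ be a subsequential limit of the rescaled processes. Apply (3.3) to bounded Lipschitz functions, with a gap of length $\lceil n^{1/4}\rceil$. This shows that $B$ has independent increments. It is continuous and centred, and (3.5) with uniform integrability shows that $B_t$ has covariance $t\Sigma$. By Lévy's characterization, $B$ is Brownian motion with covariance $\Sigma$.

*Nondegeneracy.* Let $v\ne0$. Since $\mathcal S$ spans $\mathbb R^d$, we can choose the ten directions so that $\langle v,e_6\rangle\ne0$. On the cube obtained by freeing all the $\{6,7\}$-slots of $\omega\in\Omega_n$, the variable $X_n$ has variance at least $cJ(\omega)$. These cubes partition $\Omega_n$. By Proposition 2.7,
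$$\sum_nz^nZ(n)\sigma_n^2\ge c\sum_{\omega\in\Omega}w_z(\omega)J(\omega)\ge c\,\chi(z)^2\ge\frac c{(z_c-z)^2}.$$
Since $Z(n)\le C\mu_c^n$, this is incompatible with $\sigma_n^2=o(n)$. Hence $\langle v,\Sigma v\rangle>0$. ∎

## 4 Remarks and open problems

### 4.1 The infinite walk

By (3.4), the law of the first $a$ letters under $\mathbb P_n$ converges as $n\to\infty$. The total variation error is $O((n-a)^{-1/10})$, uniformly in $a<n$. The infinite self-avoiding walk therefore exists whenever $\mathcal S$ has ten central directions.

### 4.2 Why ten?

Three requirements use disjoint sets of directions.

* Lemma 2.5 uses five, so that the concentration bound $K^{-5/2}$ beats the roughly $K^2$ displacements that can cause an intersection.
* The switch uses one, along which the walks slide.
* Four more are needed to make the number of available switches of order $K^2$, up to subpolynomial factors.

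Reaching dimension five would require these roles to share directions.

### 4.3 Questions

**Question 4.1.** Do the conclusions of Theorems 1.3 and 1.4 hold for every finite-range symmetric walk on $\mathbb Z^d$ with $5\le d\le9$?

**Question 4.2.** Is there a $d_0$ such that the bubble condition holds on every transitive graph of polynomial growth of degree at least $d_0$? Nilpotent groups with cyclic centre are the natural test case.

**Question 4.3.** Can a switching argument prove the triangle condition for percolation on every Cayley graph of $\mathbb Z^d$, for some fixed $d$?
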